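\documentclass[letterpaper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\tL}{\calL^\diamondsuit}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rmn}{\mathrm{n}}
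\newcommand{\kr}{k_{\mathrm{r}}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Span}{span}

\title{A complete spectral stability criterion for periodic waves of KdV-like equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A spectrally stable periodic wave of a KdV-like equation must be stable to
co-periodic perturbations and to slow modulations. Both conditions are well
understood. Outside of integrable and perturbative regimes, however, they have
not been known to be sufficient, because eigenvalues of opposite Krein
signature might collide away from the origin. We prove that they are
sufficient, for every nonlinearity and every amplitude, and that together they
amount to the nonnegativity of one explicit quartic polynomial. As an
application, all periodic waves of $u_t+u_{xxx}+f(u)_x=0$ are spectrally stable
if and only if $f'''\le0$. For $f(u)=u^p$ with $1<p\le3$ we also obtain the
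stability of the entire family of positive waves with zero integration
constant.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the spectrum on $L^2(\R)$ of the problem
\begin{equation}\label{e:evp}
\partial_x\calL u=\lambda u,\qquad \calL=\calH''(U)+c,
\end{equation}
where $U(x-ct)$ is a periodic traveling wave of
\begin{equation}\label{e:pde}
\partial_tu=\partial_x\calH'(u),\qquad
\calH(u)=\int\Big(\tfrac12\kappa(u)u_x^2-F(u)\Big)\,\rmd x.
\end{equation}
For $\kappa\equiv1$ and $f=F'$ this is the generalized KdV equation
$u_t+u_{xxx}+f(u)_x=0$. Our only hypotheses are:
\begin{enumerate}
\item $U$ is nonconstant, with least period $T$;
\item $F$ and $\kappa$ are smooth, and $\kappa>0$, on an open interval
containing the range of $U$.
\end{enumerate}
The profile satisfies
\begin{equation}\label{e:profile}
\tfrac12\kappa(U)U_x^2=E+aU+\tfrac12cU^2-F(U)
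\end{equation}
for some constants $E$ and $a$, and it belongs to a smooth family parametrized
by $(E,a,c)$. The wave is \emph{spectrally stable} if
$\sigma(\partial_x\calL)\subset\rmi\R$. Our goal is to prove that this happens
if and only if
\begin{equation}\label{e:criterion}
\frac{\partial}{\partial E}\int_0^{T}\big(U(x)-z\big)^4\,\rmd x\ge0
\quad\text{for every }z\in\R.
\end{equation}
Here $a$ and $c$ are held fixed, while $U$ and $T$ vary with $E$.

Two necessary conditions for stability are known. The first is stability to
perturbations of period $T$, which is decided by a Hamiltonian--Krein index
\cite{BJK,BMR16}. The second is modulational stability, which concerns the
spectrum near the origin and is tied to the hyperbolicity of the Whitham system
\cite{BJ,BNR}. Neither condition addresses the ``high-frequency'' instabilities
created when Bloch eigenvalues collide at a nonzero point of the imaginary axis
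\cite{DT}. Such instabilities do occur in other Hamiltonian systems, for
example for Stokes waves \cite{BCMV}. For \eqref{e:pde} they have been excluded
by complete integrability \cite{BD,DN}, and by perturbation arguments such as
the small-amplitude analysis of \cite{HK}. A function which detects them was
introduced in \cite{BHM} and evaluated numerically. To the best of our
knowledge, no sufficient condition for stability has been available for general
waves of a nonintegrable equation.

One lemma below uses a device of Kapitula and Stefanov \cite{KS}, who treat solitary
waves. They factor $\partial_x=\calS\calJ\calS^*$, with
$\calS=|\partial_x|^{1/2}$ and $\calJ$ the Hilbert transform, and replace
$\calL$ by the sandwiched operator $\calS^*\calL\calS$, which has the same
negative index. We first apply a transformation of similar form, a change of variable
which turns every wave into a cosine and makes $\calL$ depend \emph{linearly}
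on a single positive function. We then use the half derivative of \cite{KS},
and it shows that co-periodic stability is equivalent to the nonnegativity of a
quadratic form on a fixed subspace. The co-periodically stable waves of all the
equations \eqref{e:pde} therefore form one convex set, and this set contains a
problem with constant coefficients. Two difficulties remain:
\begin{enumerate}
\item the Bloch problems have eigenvalues of both Krein signatures, so the
index alone does not prevent collisions along a deformation;
\item the locations of such collisions cannot be computed, since the equation
is not integrable.
\end{enumerate}
We resolve both by counting. Collisions occur at zeros of an entire function,
and a rotation number argument shows that the real zeros of this function
already account for all of them. The outcome is Theorem~\ref{t:main}.

Section~\ref{s:prelim} contains elementary facts about the quartic in
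\eqref{e:criterion}. In Section~\ref{s:equiv} we reformulate \eqref{e:evp} and
analyze the co-periodic and modulational parts of the spectrum.
Section~\ref{s:main} contains the counting argument and the main theorem.
Applications are given in Section~\ref{s:appl}.

\section{Preliminaries}\label{s:prelim}

We write $\rmn(\cdot)$ for the negative index of a quadratic form or a
self-adjoint operator, and $\calP_2$ for the polynomials of degree at most two.

\subsection{The profile}

The range of $U$ is an interval $[U_-,U_+]=[U_0-A,U_0+A]$ whose endpoints are
consecutive simple zeros of the right side of \eqref{e:profile}. Hence
\begin{equation}\label{e:w}
U_x^2=(U-U_-)(U_+-U)\,w(U),
\end{equation}
where $w$ is smooth and positive on $[U_-,U_+]$. After a translation,
\begin{equation}\label{e:theta}
U(x)=U_0+A\cos\theta(x),\qquad \theta_x=\sqrt{w(U)},\qquad
\theta(x+T)=\theta(x)+2\pi.
\end{equation}
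Throughout the paper $y=\cos\theta$. We associate with the wave the function
\begin{equation}\label{e:G}
G(y)=\big(\kappa w^{3/2}\big)(U_0+Ay),\qquad -1\le y\le1.
\end{equation}
Any smooth positive function $G$ on $[-1,1]$ will be called a \emph{weight}. A
weight defines a linear functional on $C^\infty[-1,1]$ by
\begin{equation}\label{e:Lambda}
\Lambda(h)=\int_0^{2\pi}\Big(\frac hG\Big)_{\!y}\cos\theta\,\rmd\theta
=\int_0^{2\pi}\Big(\frac hG\Big)_{\!yy}\sin^2\theta\,\rmd\theta.
\end{equation}
The identity
\begin{equation}\label{e:parts}
\Big(\frac hG\Big)_{\!y}\cos\theta
=-\partial_\theta\Big(\frac hG\cot\theta\Big)-\frac{h}{G\sin^2\theta}
\end{equation}
shows that
\begin{equation}\label{e:neg}
\Lambda(h)=-\int_0^{2\pi}\frac{h}{G\sin^2\theta}\,\rmd\theta
\qquad\text{if }h(\pm1)=0.
\end{equation}

\begin{lemma}\label{l:dE}
For the weight \eqref{e:G}, condition \eqref{e:criterion} is equivalent to
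\begin{equation}\tag{P}\label{P}
\Lambda(\ell^4)\ge0\quad\text{for every real polynomial $\ell$ of degree at most one.}
\end{equation}
\end{lemma}

\begin{proof}
Freeze $U_0$ and $A$, so that $y=(U-U_0)/A$ is a fixed coordinate. Let $R$ be
twice the right side of \eqref{e:profile}, so $R=A^2(1-y^2)\kappa w$. When $E$
is increased by a small $\epsilon$, we have for any polynomial $h$
\[
\int_0^Th\,\rmd x=2A\int h\,\kappa^{1/2}\,(R+2\epsilon)_+^{-1/2}\,\rmd y,
\]
where the last integral is taken over a small neighborhood of $[-1,1]$. The
zeros of $R$ are simple. The distributions $R_+^\nu$ therefore continue
analytically to all $\nu$ other than the negative integers, and the usual rules
of calculus persist. In particular
$\partial_y^2(1-y^2)_+^{1/2}=-(1-y^2)_+^{-3/2}$, and
\[
\partial_E\int_0^Th\,\rmd x
=-\frac2{A^2}\Big\langle(1-y^2)_+^{-3/2},\frac hG\Big\rangle
=\frac2{A^2}\int_{-1}^1\Big(\frac hG\Big)_{\!yy}\sqrt{1-y^2}\,\rmd y
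=\frac{\Lambda(h)}{A^2}.
\]
Now take $h=(U_0+Ay-z)^4$. Constant $\ell$ corresponds to the limit
$z\to\infty$.
\end{proof}

\subsection{The quartic and its invariants}

Let $H(h_1,h_2)=\Lambda(h_1h_2)$, regarded as a symmetric form on $\calP_2$.
With $\Lambda_j=\Lambda(y^j)$, set
\[
I_2=\Lambda_0\Lambda_4-4\Lambda_1\Lambda_3+3\Lambda_2^2,\qquad
I_3=\det(\Lambda_{i+j})_{i,j=0}^2,\qquad \Delta=I_2^3-27I_3^2.
\]
These are the classical invariants of the binary quartic
$\ell\mapsto\Lambda(\ell^4)$, whose discriminant is $256\Delta$. Thus
$\Delta<0$ if and only if the quartic has, on the projective line, two simple
real roots and a pair of nonreal roots.

\begin{lemma}\label{l:quartic}
A weight satisfies \eqref{P} if and only if $\rmn(H)=1$ and $\Delta\ge0$. In
that case $I_3<0$.
\end{lemma}

\begin{proof}
Let $\ell_\pm$ be positive multiples of $1\pm y$, and put
\[
b_j=-\Lambda(\ell_+^j\ell_-^{4-j}),\qquad
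B(\alpha,\beta)=-\Lambda\big((\alpha\ell_++\beta\ell_-)^4\big)
=\sum_{j=0}^4\binom4jb_j\alpha^j\beta^{4-j}.
\]
Then \eqref{P} says that $B\le0$. By \eqref{e:neg} and the Cauchy--Schwarz
inequality, $b_1,b_2,b_3>0$ and $b_2^2<b_1b_3$. We scale $\ell_\pm$ so that
$b_2=1$ and $b_1=b_3=b>1$. The form $H$ is negative on $\ell_+\ell_-$. On the
$H$-orthogonal complement of this vector, in the basis
$\ell_\pm^2-b\ell_+\ell_-$, its matrix is
\[
\Sigma=\begin{pmatrix}b^2-b_4&b^2-1\\ b^2-1&b^2-b_0\end{pmatrix}.
\]
If $B\le0$, then $b_0,b_4\le0$ and $\Sigma$ is positive definite. Hence
$\rmn(H)=1$ and $I_3<0$. Moreover $B$ has no simple real root, so $\Delta\ge0$.

Suppose instead that $B$ takes a positive value. The quadratic form
$\partial_\alpha\partial_\beta B=12(b\alpha^2+2\alpha\beta+b\beta^2)$ is
definite, so by Rolle's theorem $B$ has a pair of nonreal roots. If $B$ changes
sign, its other two roots are real and simple, and $\Delta<0$. If $B\ge0$, then
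$B(1,-1)\ge0$ gives $b_0+b_4\ge8b-6>2$. The value of $\Sigma$ on $(1,-1)$ is
then $2-b_0-b_4<0$, and $\rmn(H)\ge2$.
\end{proof}

\section{The sandwiched eigenvalue problem}\label{s:equiv}

\subsection{The reformulation}

For a weight $G$ define the $2\pi$-periodic operator
\begin{equation}\label{e:LG}
\calL_G=-\partial_\theta\,G(y)\,\partial_\theta-(yG)_y,\qquad y=\cos\theta.
\end{equation}
It is linear in $G$, and $\calL_G\sin\theta=0$. Where $\sin\theta\neq0$ we have
$\partial_y=-(\sin\theta)^{-1}\partial_\theta$, and a direct computation gives
\begin{equation}\label{e:psi}
\calL_Gu=\psi_y,\qquad
\psi=G\sin^2\theta\,\Big(\frac u{\sin\theta}\Big)_{\!\theta}
=G\,(u_\theta\sin\theta-u\cos\theta).
\end{equation}

\begin{lemma}\label{l:similar}
If $G$ is given by \eqref{e:G}, then $\partial_x\calL$ is similar to
$\partial_\theta\calL_G$, both on $L^2(\R)$ and on periodic functions.
\end{lemma}

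\begin{proof}
Set $(\calS u)(x)=\theta_x(x)\,u(\theta(x))$. This is an isomorphism of the
relevant Sobolev spaces, and $\calS^*$ is composition with $\theta^{-1}$. The
chain rule reads $\partial_x=\calS\partial_\theta\calS^*$, so
\[
\calS^{-1}(\partial_x\calL)\calS=\partial_\theta(\calS^*\calL\calS).
\]
The operator $\calS^*\calL\calS$ is real, symmetric and of second order, with
leading coefficient $-\kappa\theta_x^3=-G$. It therefore differs from $\calL_G$
by a multiplication operator. Both annihilate $\sin\theta$, because
$\calS\sin\theta=-U_x/A$ and $\calL U_x=0$. Hence they coincide.
\end{proof}

From now on $G$ is an arbitrary weight. For $\lambda\ne0$ the substitution
$u=v_\theta$, $v=\calL_Gu/\lambda$ identifies the solutions of
$\partial_\theta\calL_Gu=\lambda u$ with those of
\begin{equation}\label{e:v}
\calL_Gv_\theta=\lambda v.
\end{equation}
Let $\tau(\lambda)$ be the trace of the monodromy matrix of \eqref{e:v}. It is
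entire, and real for real $\lambda$. The monodromy has determinant one, since
the system for $(v,v_\theta,Gv_{\theta\theta})$ is trace-free. The formal
adjoint of $\calL_G\partial_\theta-\lambda$ is
$-(\partial_\theta\calL_G+\lambda)$, so the Floquet multipliers at $-\lambda$
are the reciprocals of those at $\lambda$. The multipliers are thus the roots
$\mu_1,\mu_2,\mu_3$ of
\begin{equation}\label{e:Pdef}
P(\lambda,\mu)=\mu^3-\tau(\lambda)\mu^2+\tau(-\lambda)\mu-1.
\end{equation}
By Floquet theory (see, e.g., \cite{BJ}), $\lambda$ belongs to the $L^2(\R)$
spectrum of $\partial_\theta\calL_G$ if and only if $P(\lambda,\mu)=0$ for some
$\mu$ with $|\mu|=1$.

Multiplying $G$ by a positive constant only rescales $\lambda$ and $\Lambda$.
We call $G$ \emph{normalized} if $\int_0^{2\pi}G^{-1/3}\,\rmd\theta=1$. For
such a weight we may run the proof of Lemma~\ref{l:similar} backwards, with a
new variable $x$ defined by $\theta_x=G^{1/3}$. This turns \eqref{e:v} into
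\begin{equation}\label{e:W}
-v_{xxx}+W(x)v_x=\lambda v,
\end{equation}
where $W$ is real, has period one, and depends continuously on
$G\in C^\infty[-1,1]$. The multipliers are unchanged.

\subsection{The co-periodic index}

Let $X$ be the space of $2\pi$-periodic $L^2$ functions orthogonal to $1$,
$\cos\theta$ and $\sin\theta$, and let $Z$ be the space of even $H^1$ functions
in $X$. Denote by $\kr$ the number of positive eigenvalues of
$\partial_\theta\calL_G$ on $2\pi$-periodic functions, counted with geometric
multiplicity.

\begin{lemma}\label{l:index}
Every $2\pi$-periodic eigenvalue of $\partial_\theta\calL_G$ is real or purely
imaginary, and $\kr=\rmn(\calL_G|_Z)$. In particular, the weights with $\kr=0$
form a convex cone.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $X$, and let $\lambda\neq0$. An
eigenfunction $u$ is orthogonal to $1$ and $\cos\theta$, so $u_1=\Pi u$ is a
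nonzero solution of $\partial_\theta\Pi\calL_Gu_1=\lambda u_1$. Conversely, if
$u_1\in X$ solves this equation, then
$\calL_Gu_1=\Pi\calL_Gu_1+\alpha+\beta\cos\theta$ for some constants
$\alpha,\beta$, and $u=u_1-\beta\lambda^{-1}\sin\theta$ is an eigenfunction.

As in \cite{KS}, put $u_1=|\partial_\theta|^{1/2}\zeta$. The problem on $X$
becomes
\[
\calJ\tL\zeta=\lambda\zeta,\qquad
\calJ=\partial_\theta|\partial_\theta|^{-1},\qquad
\tL=|\partial_\theta|^{1/2}\,\Pi\calL_G\,|\partial_\theta|^{1/2}.
\]
The operator $\tL$, with form domain $H^{3/2}\cap X$, is self-adjoint and
bounded below. It has compact resolvent and preserves parity. The unitary
operator $\calJ$ exchanges even and odd functions, and $\calJ^2=-1$. Let
$\calL_+$ and $\calL_-$ be the restrictions of $\tL$ and $\calJ^{-1}\tL\calJ$
to even functions. Writing $\zeta=\zeta_1+\calJ\zeta_2$ with $\zeta_1,\zeta_2$
even, we obtain
\[
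\calL_+\zeta_1=\lambda\zeta_2,\qquad \calL_-\zeta_2=-\lambda\zeta_1.
\]
Since $\sin\theta>0$ on $(0,\pi)$, Sturm--Liouville theory shows that $\calL_G$
is nonnegative on odd functions, with kernel $\Span\{\sin\theta\}$. Thus
$\calL_-$ is positive definite, and the system is equivalent to
\[
(\calL_++\lambda^2\calL_-^{-1})\zeta_1=0.
\]
Pairing with $\zeta_1$ shows that $\lambda^2$ is real.

The eigenvalues of $\calL_++t\calL_-^{-1}$ are continuous and strictly
increasing in $t\ge0$. They are all positive for large $t$, since otherwise
compactness would produce a unit vector annihilated by $\calL_-^{-1}$. Hence
$\kr=\rmn(\calL_+)$. This equals $\rmn(\calL_G|_Z)$, because
$|\partial_\theta|^{1/2}$ maps the form domain of $\calL_+$ bijectively onto
$Z$. The last assertion holds because $\calL_G$ is linear in $G$ and $Z$ does
not depend on $G$.
\end{proof}

\begin{lemma}\label{l:H}
For every weight, $\kr=\rmn(H)-1$.
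\end{lemma}

\begin{proof}
Identify $Z$ with the set of $u\in H^1(0,\pi)$ such that
$\int_0^\pi u\,\rmd\theta=\int_0^\pi u\cos\theta\,\rmd\theta=0$. We must
compute the negative index on $Z$ of
\[
\fq(u)=\int_0^\pi\big(Gu_\theta^2-(yG)_yu^2\big)\,\rmd\theta.
\]
The subspace $Z_0=Z\cap H_0^1(0,\pi)$ has codimension at most two in $Z$. The
form $\fq$ is positive definite there, because $\sin\theta\notin Z$.

Let $Y$ be the four-dimensional space of functions on $[0,\pi]$ with
$\calL_Gu\in\Span\{1,\cos\theta\}$, no boundary conditions being imposed. By
\eqref{e:psi}, the map $u\mapsto\psi$ sends $Y$ into $\calP_2$. Its kernel is
$\Span\{\sin\theta\}$, so it is onto. For $u\in Y$ and $h\in\calP_2$, formulas
\eqref{e:parts} and \eqref{e:psi} give
\[
\Big(\frac{h\psi}G\Big)_{\!y}\cos\theta
=-\partial_\theta\big[h\,(u_\theta\cos\theta+u\sin\theta)\big]-h_yu.
\]
Integrating over $(0,\pi)$, we find
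\begin{equation}\label{e:green}
\tfrac12H(h,\psi)=-\big[h\,u_\theta\cos\theta\big]_0^\pi-\int_0^\pi h_yu\,\rmd\theta.
\end{equation}
The choice $h=1-y^2$ yields
$H(1-y^2,\psi)=4\int_0^\pi u\cos\theta\,\rmd\theta$. The remaining constraint
$\int_0^\pi u\,\rmd\theta=0$ determines the multiple of $\sin\theta$ in $u$.
Hence $u\mapsto\psi$ is an isomorphism from $Y\cap Z$ onto the $H$-orthogonal
complement of $1-y^2$. By \eqref{e:neg} the form $H$ is negative on $1-y^2$, so
this complement has dimension two and negative index $\rmn(H)-1$.

Now let $u\in Y\cap Z$ and take $h=\psi$ in \eqref{e:green}. We have
$\int_0^\pi u\calL_Gu\,\rmd\theta=0$, and $\psi=-Gu\cos\theta$ at the
endpoints. Therefore
\[
\tfrac12H(\psi,\psi)=\big[Guu_\theta\big]_0^\pi=\fq(u).
\]
Finally, $Y\cap Z$ is $\fq$-orthogonal to $Z_0$. It follows that
$Z=Z_0\oplus(Y\cap Z)$, and that $\rmn(\fq|_Z)=\rmn(H)-1$.
\end{proof}

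\begin{remark}
Formulas for the co-periodic Hamiltonian--Krein index in terms of the Hessian
of the classical action were obtained, under nondegeneracy assumptions, in
\cite{BJK,BMR16}. The form $H$ plays the role of that Hessian here. The
treatment of the pair $\calL_\pm$ is classical \cite{G}. We have given proofs
because we need the count for every weight, degenerate or not.
\end{remark}

\subsection{The multipliers near the origin}

\begin{lemma}\label{l:origin}
As $(\lambda,\eta)\to(0,0)$,
\begin{equation}\label{e:origin}
P(\lambda,1+\eta)=\eta^3-\tfrac14I_2\lambda^2\eta-\tfrac14I_3\lambda^3
+O\big((|\lambda|+|\eta|)^4\big).
\end{equation}
In particular, $P(0,\mu)=(\mu-1)^3$. If $\Delta<0$, then
$\partial_\theta\calL_G$ has spectrum in the open right half-plane.
\end{lemma}

\begin{proof}
The Taylor coefficients of $P$ and the numbers $\Lambda_j$ depend continuously
on $G\in C^1[-1,1]$. It therefore suffices to prove \eqref{e:origin} when $G$
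is a polynomial. We may then compute the monodromy along a line
$\Im\theta=\epsilon$, with $\epsilon>0$ small, on which $\sin\theta\ne0$. By
\eqref{e:psi}, equation \eqref{e:v} reads
$(G\sin^3\theta\,v_{yy})_y=\lambda v$. For $\lambda\ne0$ the substitution
$\varphi=G\sin^3\theta\,v_{yy}/\lambda$, $v=\varphi_y$ transforms it into
\[
\varphi_{yyy}=\frac{\lambda\varphi}{G\sin^3\theta}.
\]
Let $h^\theta(z)=\varphi+\varphi_y(z-y)+\frac12\varphi_{yy}(z-y)^2$. This is a
curve in $\calP_2$, and it satisfies the equivalent periodic system
\[
\partial_\theta h^\theta(z)=-\lambda\,\frac{(z-y)^2\,h^\theta(y)}{2G\sin^2\theta}.
\]
Integrating \eqref{e:parts} over a period of the line, we see that the
monodromy of this system is $1+\lambda K+O(\lambda^2)$, where
$(Kh)(z)=\frac12\Lambda\big((z-y)^2h(y)\big)$. In the basis $1,z,z^2$,
\[
K=\frac12\begin{pmatrix}\Lambda_2&\Lambda_3&\Lambda_4\\
-2\Lambda_1&-2\Lambda_2&-2\Lambda_3\\ \Lambda_0&\Lambda_1&\Lambda_2\end{pmatrix},
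\qquad
\chi(t):=\det(t-K)=t^3-\tfrac14I_2t-\tfrac14I_3.
\]
This proves \eqref{e:origin}.

For any weight, it follows that $\lambda^{-3}P(\lambda,1+\lambda t)$ is a monic
cubic in $t$ which is entire in $\lambda$ and equals $\chi(t)$ at $\lambda=0$.
The discriminant of $\chi$ is $\Delta/16$. If $\Delta<0$, then $\chi$ has a
simple nonreal root $t_0$, and there is an analytic multiplier
$\mu(\lambda)=1+t_0\lambda+O(\lambda^2)$. Solving $\mu(\lambda)=\rme^{\rmi\xi}$
for small real $\xi$ gives the spectral points
$\lambda=\rmi\xi/t_0+O(\xi^2)$. These have positive real part for one sign of
$\xi$.
\end{proof}

\begin{remark}
For $\kappa\equiv1$, the cubic normal form and the instability criterion given
by its discriminant are due to Bronski and Johnson \cite{BJ}. For general
$\kappa$, and for the relation with the Whitham system, see \cite{BNR}. What we
need in addition is the expression of the coefficients as invariants of the
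quartic.
\end{remark}

\subsection{An example}\label{s:example}

Let $G\equiv1$, so that $\calL_G=-\partial_\theta^2-1$. The spectrum of
$\partial_\theta\calL_G$ is purely imaginary, and $\kr=0$. Condition \eqref{P}
holds, since $\Lambda((y-z)^4)=12\pi z^2+3\pi$. After normalization we obtain
\eqref{e:W} with $W\equiv-4\pi^2$. For $\lambda=\nu^3+4\pi^2\nu$ with $\nu>0$,
its solutions are spanned by the functions $\rme^{kx}$ with
\begin{equation}\label{e:const}
k=-\nu,\qquad k=\frac\nu2\pm\rmi\rho_0(\lambda),\qquad
\rho_0(\lambda)=\sqrt{4\pi^2+\tfrac34\nu^2}.
\end{equation}
Note that $\rho_0(0^+)=2\pi$, and that
$\rho_0(\lambda)=\frac{\sqrt3}2\lambda^{1/3}+o(1)$ as $\lambda\to\infty$.

\section{The stability theorem}\label{s:main}

Eigenvalues with a given Floquet multiplier $\mu$ collide only where
$P=\partial_\lambda P=0$. We therefore consider the resultant
\[
\Phi(\lambda)=\prod_{j=1}^3(\partial_\lambda P)\big(\lambda,\mu_j(\lambda)\big).
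\]
This is essentially the bifurcation index of Bronski, Hur and Marangell
\cite{BHM}. Write $\tau_\pm=\tau(\pm\lambda)$ and
$\tau'_\pm=\tau'(\pm\lambda)$. Then
$\partial_\lambda P=-\mu(\tau_+'\mu+\tau_-')$, and so
\begin{equation}\label{e:Phi1}
-\Phi=(\tau_+')^3+\tau_-\tau_-'(\tau_+')^2+\tau_+\tau_+'(\tau_-')^2+(\tau_-')^3.
\end{equation}
Thus $\Phi$ is entire, even, and real on the real axis. Where the multipliers
are distinct, implicit differentiation gives
\begin{equation}\label{e:Phi2}
\Phi=\mu_1'\mu_2'\mu_3'\prod_{i<j}(\mu_i-\mu_j)^2.
\end{equation}

The behavior of $\Phi$ at the origin follows from Lemma~\ref{l:origin} and its
proof. We have $\mu_j=1+\lambda t_j+o(\lambda)$, where the $t_j$ are the roots
of $\chi$. By \eqref{e:origin},
$(\partial_\lambda P)(\lambda,\mu_j)=-t_j\chi'(t_j)\lambda^2+o(\lambda^2)$.
Since $\prod t_j=I_3/4$ and $\prod\chi'(t_j)=-\Delta/16$, and since $\Phi$ is
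even,
\begin{equation}\label{e:Phi0}
\Phi(\lambda)=\tfrac1{64}I_3\Delta\,\lambda^6+O(\lambda^8).
\end{equation}

We next count all the zeros of $\Phi$ in a large disc. Put
$r_N=\frac{2\pi}{\sqrt3}(N+\frac12)$.

\begin{lemma}\label{l:large}
Let $G_s$, $0\le s\le1$, be a continuous path of normalized weights. The
following statements hold uniformly in $s$.
\begin{enumerate}
\item As $r\to+\infty$,
\[
\tau(r^3)=2\rme^{r/2}\Big(\cos\tfrac{\sqrt3}2r+O(r^{-1})\Big),\qquad
\tau(-r^3)=\rme^r\big(1+O(r^{-1})\big).
\]
\item For all large integers $N$, the function $\Phi$ has exactly $4N$ zeros in
$|\lambda|<r_N^3$, counted with multiplicity, and $\Phi(r_N^3)>0$.
\item If $|\mu|=1$ and $\mu\ne1$, then for all large integers $N$ the function
$P(\cdot,\mu)$ has no zero on $|\lambda|=(2\pi N)^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k^3=-\lambda$. In the variables $V=(v,v_x/k,v_{xx}/k^2)$, equation
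\eqref{e:W} becomes $V_x=(k\mathsf C+O(|k|^{-1}))V$, where $\mathsf C$ is a
cyclic permutation matrix. If $\lambda=r^3$, then $k\mathsf C$ is a normal
matrix with eigenvalues $k_1=-r$ and $k_{2,3}=r\rme^{\pm\rmi\pi/3}$. Set
\[
m(r)=\max_j\Re k_j,\qquad \tau_0(\lambda)=\sum_j\rme^{k_j}.
\]
For complex $r$ with $|r|\ge2$ we have
\begin{equation}\label{e:tau}
|\tau(r^3)-\tau_0(r^3)|\le C|r|^{-1}\rme^{m(r)},\qquad
|\tau'(r^3)-\tau_0'(r^3)|\le C|r|^{-3}\rme^{m(r)}.
\end{equation}
The first estimate follows from Duhamel's formula and Gronwall's inequality,
and the second from Cauchy's estimate in the variable $r$. This proves (a).

For (b) it suffices, by evenness, to estimate $\Phi$ for $|\arg r|\le\pi/6$. In
this sector
\[
m(r)=\tfrac12\Re r+\tfrac{\sqrt3}2|\Im r|,\qquad m(-r)=\Re r,\qquad
m(r)\le m(-r)\le2m(r).
\]
Let $\Phi_0$ be the function \eqref{e:Phi1} formed with $\tau_0$. Each of the
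four terms in \eqref{e:Phi1} is $O(|r|^{-6}\rme^{2m(r)+2m(-r)})$, and
\eqref{e:tau} gives
\[
|\Phi-\Phi_0|\le C|r|^{-7}\rme^{3\Re r+\sqrt3|\Im r|}.
\]
On the other hand, \eqref{e:Phi2} with $\mu_j=\rme^{k_j}$ gives
\[
\Phi_0=-\frac1{27\lambda^2}\prod_{i<j}(\rme^{k_i}-\rme^{k_j})^2
=\frac{4\rme^{3r}}{27r^6}\,\sin^2\!\big(\tfrac{\sqrt3}2r\big)\,
(1-\rme^{k_1-k_2})^2(1-\rme^{k_1-k_3})^2,
\]
and $|\rme^{k_1-k_j}|\le\rme^{-\Re r}$ in the sector for $j=2,3$. Hence
$\Phi_0(0)=1$, and the zeros of $\Phi_0$ are the double zeros
$\lambda=\pm(2\pi n/\sqrt3)^3$, $n\ge1$. On $|r|=r_N$ we have
$|\sin(\sqrt3r/2)|^2\ge C^{-1}\rme^{\sqrt3|\Im r|}$, so that
$\Phi/\Phi_0=1+O(N^{-1})$. Rouch\'e's theorem now yields (b).

For (c), the identity $P(-\lambda,1/\mu)=-\mu^{-3}P(\lambda,\mu)$ again reduces
matters to $|\arg r|\le\pi/6$. By \eqref{e:tau},
\[
P(r^3,\mu)=\mu\rme^r\big(1-\mu\rme^{\zeta}+O(|r|^{-1})\big),\qquad
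\zeta=r\rme^{\mp2\pi\rmi/3}\ \text{ for }\pm\Im r\ge0.
\]
Since $\mu\ne1$, the circles $|\zeta|=2\pi N$ stay a fixed distance from the
zeros of $1-\mu\rme^\zeta$. This function is therefore bounded away from zero
on these circles.
\end{proof}

The next result is the heart of the matter. It uses the convexity obtained in
Lemma~\ref{l:index} to locate all but two of the zeros of $\Phi$.

\begin{proposition}\label{p:real}
Suppose that $\kr=0$. Then $\Phi$ has at most two nonreal zeros. If in addition
$I_3\Delta\le0$, then all the zeros of $\Phi$ are real.
\end{proposition}

\begin{proof}
We may assume that $G$ is normalized. Let $G_s$ be the normalization of
$(1-s)+sG$. By Lemma~\ref{l:index} and Section~\ref{s:example}, $\kr=0$ for
every $s\in[0,1]$.

\smallskip
\emph{Step 1: one multiplier splits off.} For $\lambda>0$ we have
$P(\lambda,1)\ne0$, because $\kr=0$. Since
$P(\lambda,1)=\tau(-\lambda)-\tau(\lambda)$ is positive for large $\lambda$, it
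is positive for all $\lambda>0$. As $P(\lambda,0)=-1$, the number of
multipliers in $(0,1)$ is odd. It is not three, since their product is one.
Thus there is exactly one multiplier $\mu_1\in(0,1)$. It is simple, and hence
analytic in $\lambda$ and continuous in $(\lambda,s)$. The other two are
\begin{equation}\label{e:D}
\mu_{2,3}=\mu_1^{-1/2}\big(D\pm\sqrt{D^2-1}\big),\qquad
D=\tfrac12\mu_1^{1/2}(\tau-\mu_1).
\end{equation}
By Lemma~\ref{l:origin}, $D\to1$ as $\lambda\to0^+$. The relation
$\mu_1^{-1}=\tau_--\tau_+\mu_1+\mu_1^2$ and Lemma~\ref{l:large}(a) give
$\mu_1(r^3)=\rme^{-r}(1+O(r^{-1}))$, and so
\begin{equation}\label{e:Dlarge}
D(r^3)=\cos\tfrac{\sqrt3}2r+O(r^{-1}),\qquad r\to+\infty.
\end{equation}
Both limits are uniform in $s$.

\smallskip
\emph{Step 2: the rotation number.} Let $M(\lambda,s)$ be the real monodromy
matrix of \eqref{e:W} in the variables $(v,v_x,v_{xx})$. The range of $M-\mu_1$
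is an invariant plane which depends continuously on
$(\lambda,s)\in(0,\infty)\times[0,1]$. At $s=0$ it is spanned by the real and
imaginary parts of $(1,k,k^2)$, with $k$ the nonreal exponent in
\eqref{e:const}. In this frame, suitably ordered, $\mu_1^{1/2}M$ is the
rotation through the angle $\rho_0(\lambda)$.

Extend the frame continuously to all $s\in[0,1]$. The restriction of
$\mu_1^{1/2}M$ to the plane then becomes a continuous map into
$\mathrm{SL}_2(\R)$ with trace $2D$. The parameter set is simply connected, so
the action of these matrices on the circle of rays has a continuous lift to
$\R$. We choose the lift which is translation by $\rho_0(\lambda)$ at $s=0$.
Its Poincar\'e rotation number $\rho(\lambda,s)$ is continuous, and
\[
\rho(\lambda,0)=\rho_0(\lambda),\qquad
\cos\rho=\max\{-1,\min\{1,D\}\}.
\]

Fix $\lambda>0$ so small that $\rho_0(\lambda)<5\pi/2$ and $D>0$ for all $s$.
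Then $\rho$ cannot cross $5\pi/2$ as $s$ varies, so $\rho(\lambda,1)<5\pi/2$.
Next let $N$ be large. By \eqref{e:Dlarge}, $|D(r_N^3)|<1$ for all $s$. Hence
$\rho(r_N^3,1)$ lies in $(N\pi,(N+1)\pi)$, as $\rho_0(r_N^3)$ does.

From now on $s=1$. By the intermediate value theorem we can choose
\[
0<\lambda_2<\lambda_3<\dots<\lambda_N=r_N^3\qquad\text{with}\qquad
n\pi<\rho(\lambda_n)<(n+1)\pi,\quad \Phi(\lambda_n)\neq0.
\]

\smallskip
\emph{Step 3: two zeros in each interval.} Substituting \eqref{e:D} into
\eqref{e:Phi2}, we find for $\lambda>0$ that
\[
\Phi=\frac{4\mu_1'}{\mu_1^2}\,\big(\partial_\mu P(\lambda,\mu_1)\big)^2\,\Psi,
\qquad
\Psi=(D^2-1)\Big(\frac{\mu_1'}{2\mu_1}\Big)^2-(D')^2.
\]
All factors are real analytic, so a zero of $\Psi$ is a zero of $\Phi$ of at
least the same order. At $\lambda_n$ we have $|D|<1$ and $\Psi\neq0$, so
$\Psi(\lambda_n)<0$.

Let $3\le n\le N$. The function $\rho$ takes the value $n\pi$ in
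$(\lambda_{n-1},\lambda_n)$. The maximum of $|D|$ on this interval is therefore
at least one, and it is attained at an interior point. There $D'=0$, so
$\Psi\ge0$. It follows that $\Psi$ has at least two zeros in
$(\lambda_{n-1},\lambda_n)$, counted with multiplicity. Altogether, $\Phi$ has
at least $2N-4$ zeros in $(0,r_N^3)$.

\smallskip
\emph{Step 4: the count.} By evenness and \eqref{e:Phi0}, at least
$2(2N-4)+6=4N-2$ of the $4N$ zeros in $|\lambda|<r_N^3$ are real. If
$I_3\Delta=0$, then the zero at the origin has order at least eight, and all
$4N$ zeros are real. If $I_3\Delta<0$, then $\Phi$ is negative for small
$\lambda>0$ and positive at $r_N^3$. The number of its zeros in $(0,r_N^3)$ is
then odd, and so it is at least $2N-3$. Again all $4N$ zeros are real. Since
$N$ is arbitrarily large, the proposition follows.
\end{proof}

\begin{remark}
The zeros of $\Phi$ come from critical points of $\log\mu$ on the curve $P=0$,
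and from singular points of that curve. The idea of finding two such points on
each real oval and comparing with a global count is familiar from the spectral
theory of periodic operators; compare McKean \cite{McK} and Krichever
\cite{Kr}. Here the index of Lemma~\ref{l:index} is what separates $\mu_1$ from
the other multipliers along the whole deformation, and so fixes the number of
ovals.
\end{remark}

We can now prove the main result.

\begin{theorem}\label{t:main}
Let $U$ be a periodic traveling wave of \eqref{e:pde} which satisfies
hypotheses (a) and (b) of the Introduction. The following are equivalent:
\begin{enumerate}
\item[(i)] $U$ is spectrally stable on $L^2(\R)$;
\item[(ii)] problem \eqref{e:evp} has no $T$-periodic eigenvalue with positive
real part, and $\Delta\ge0$;
\item[(iii)] $\displaystyle\partial_E\int_0^T(U-z)^4\,\rmd x\ge0$ for every
$z\in\R$.
\end{enumerate}
\end{theorem}

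\begin{proof}
By Lemma~\ref{l:similar} we may work with $\partial_\theta\calL_G$. Periodic
eigenvalues belong to the $L^2(\R)$ spectrum, so (i) implies (ii) by
Lemma~\ref{l:origin}. By Lemmas~\ref{l:index} and~\ref{l:H}, condition (ii)
says that $\rmn(H)=1$ and $\Delta\ge0$. By Lemmas~\ref{l:quartic}
and~\ref{l:dE}, this is equivalent to \eqref{P} and to (iii).

It remains to show that \eqref{P} implies (i). Let $G_s$ be the normalization
of $\big((1-s)+s/G\big)^{-1}$. The functional $\Lambda$ is linear in $1/G$, and
constant weights satisfy \eqref{P}. Hence every $G_s$ satisfies \eqref{P}, and
so has $\kr=0$, $I_3<0$ and $\Delta\ge0$. By Proposition~\ref{p:real}, the
corresponding function $\Phi_s$ has only real zeros.

Fix $\mu\ne1$ with $|\mu|=1$. The zeros of $P_s(\cdot,\mu)$ are nonzero,
because $P_s(0,\mu)=(\mu-1)^3$. A multiple zero is also a zero of $\Phi_s$.
Consequently every purely imaginary zero of $P_s(\cdot,\mu)$ is simple.
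Moreover, the zeros are symmetric with respect to the imaginary axis, since
\[
\overline{P_s(-\bar\lambda,\mu)}=-\mu^{-3}P_s(\lambda,\mu).
\]
Take $N$ large. By Lemma~\ref{l:large}(c), the zeros in $|\lambda|<(2\pi N)^3$
are constant in number and depend continuously on $s$. Consider the set of $s$
for which all of them are purely imaginary. This set is closed, and it contains
$s=0$ by Section~\ref{s:example}. It is also open, because by symmetry a simple
zero cannot leave the imaginary axis. It therefore contains $s=1$. Since $N$ is
arbitrarily large, all zeros of $P_1(\cdot,\mu)$ are purely imaginary.

For $\mu=1$ the same conclusion follows from $\kr=0$, Lemma~\ref{l:index}, and
the symmetry of the zeros. Thus the spectrum is contained in $\rmi\R$.
\end{proof}

\begin{remark}
The leading coefficient of the quartic in (iii) is $\partial_ET$. Every wave
with $\partial_ET<0$ is therefore unstable. For instability results near a pair
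of homoclinic orbits, see \cite{C}.
\end{remark}

\begin{remark}
Theorem~\ref{t:main} is a spectral statement, and we make no claim about
nonlinear stability. For nonlinear results with localized perturbations in the
integrable KdV case, see \cite{BdR}.
\end{remark}

\section{Applications to generalized KdV equations}\label{s:appl}

The second formula in \eqref{e:Lambda} allows us to verify the criterion
without evaluating any integral.

\begin{corollary}\label{c:concave}
Let $w$ be defined by \eqref{e:w}. If $\kappa^{1/3}w^{1/2}$ is concave on
$[U_-,U_+]$, then the wave is spectrally stable.
\end{corollary}

\begin{proof}
The hypothesis says that $G^{1/3}$ is concave. The function
$(\alpha,\beta)\mapsto\alpha^4/\beta^3$ is convex on $\R\times(0,\infty)$ and
nonincreasing in $\beta$. Hence $\ell^4/G$ is convex for every affine $\ell$,
and \eqref{e:Lambda} gives \eqref{P}.
\end{proof}

We use square brackets for divided differences. By \eqref{e:profile} and
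\eqref{e:w},
\begin{equation}\label{e:divided}
\kappa(U)w(U)=2F[U_-,U_+,U]-c,\qquad (\kappa w)''(U)=4F[U_-,U_+,U,U,U].
\end{equation}
The last quantity is the value of $f'''/6$ at some point of $[U_-,U_+]$.

\begin{theorem}\label{t:third}
If $f'''\le0$ and $\kappa^{-1/3}$ is concave on the range of a periodic wave of
\eqref{e:pde}, then the wave is spectrally stable. For the equation
\begin{equation}\label{e:gkdv}
u_t+u_{xxx}+f(u)_x=0,
\end{equation}
with $f$ smooth on an open interval, all periodic waves with values in that
interval are spectrally stable if and only if $f'''\le0$ there.
\end{theorem}

\begin{proof}
If $f'''\le0$, then $\kappa w$ is concave by \eqref{e:divided}. The function
$\kappa^{1/3}w^{1/2}$ is the geometric mean of the positive concave functions
$\kappa^{-1/3}$ and $\kappa w$. It is therefore concave, and
Corollary~\ref{c:concave} applies.

Now let $\kappa\equiv1$, and suppose that $f'''>0$ on some interval
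$[U_-,U_+]$. Given $c$, choose $E$ and $a$ so that the right side of
\eqref{e:profile} vanishes at $U_\pm$. By \eqref{e:divided}, $w\to+\infty$
uniformly as $c\to-\infty$, while $w'$ and $w''>0$ do not depend on $c$. For
sufficiently negative $c$ we thus obtain a periodic wave for which
\[
(w^{-3/2})''=w^{-7/2}\Big(\tfrac{15}4(w')^2-\tfrac32ww''\Big)<0
\quad\text{on }[U_-,U_+].
\]
Then $\Lambda(1)<0$, and the wave is unstable.
\end{proof}

\begin{remark}
For $f(u)=u^2$ and $f(u)=-u^3$ the theorem recovers, without the use of a Lax
pair, the stability of the cnoidal waves of KdV \cite{BD} and of the snoidal
waves of the defocusing modified KdV equation \cite{DN}. It applies equally to
nonintegrable equations. Examples are all waves for $f(u)=-u^{2n+1}$ with
$n\ge2$, and all positive waves of the Schamel equation ($f(u)=u^{3/2}$) and of
the logarithmic KdV equation ($f(u)=u\log u$).
\end{remark}

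\subsection{Power nonlinearities}

Let $f(u)=u^p$ with $p>1$. For $a=0$ and $c>0$, the positive periodic waves of
\eqref{e:gkdv} form a family which joins a constant state to the solitary wave.
For $p=3$ these are the dnoidal waves.

\begin{theorem}\label{t:power}
If $1<p\le2$, then every positive periodic wave of $u_t+u_{xxx}+(u^p)_x=0$ is
spectrally stable. If $2<p\le3$, then every positive periodic wave with $a=0$
is spectrally stable.
\end{theorem}

\begin{proof}
The first statement is contained in Theorem~\ref{t:third}. For the second, put
$\gamma=(p-1)/2\in(\frac12,1]$ and
\[
\Gamma(U)=\frac2{p+1}\,\frac{U^{p+1}-U_-^{p+1}}{U^2-U_-^2}
=\int_0^1\big(tU^2+(1-t)U_-^2\big)^\gamma\,\rmd t.
\]
Since $a=0$, equation \eqref{e:profile} reads
$U_x^2=(U^2-U_-^2)(c-\Gamma(U))$, and $c=\Gamma(U_+)$. Hence
\[
w(U)=(U+U_-)\,\Gamma[U,U_+].
\]
For $U>0$ and $b\ge0$,
\[
\partial_U^3(U^2+b)^\gamma
=4\gamma(\gamma-1)\,U\,(U^2+b)^{\gamma-3}\big(3b+(2\gamma-1)U^2\big)\le0.
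\]
It follows that $\Gamma'''\le0$, so the positive function $\Gamma[U,U_+]$ is
concave. Thus $w^{1/2}$ is the geometric mean of two positive concave
functions, and Corollary~\ref{c:concave} applies.
\end{proof}

\begin{remark}
H\u{a}r\u{a}gu\c{s} and Kapitula \cite{HK} proved that the waves of small
amplitude in this family are spectrally stable for $2\le p<3$ and unstable for
$p>3$ (in our notation). Theorem~\ref{t:power} removes the restriction on the
amplitude, and their instability result shows that the bound $p\le3$ cannot be
improved.
\end{remark}

\addcontentsline{toc}{section}{\refname}
\end{document}
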